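\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ques}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\ob}{\mathfrak{o}}
\DeclareMathOperator\Gal{Gal}
\DeclareMathOperator\PSL{PSL}
\DeclareMathOperator\PGL{PGL}
\DeclareMathOperator\SL{SL}
\DeclareMathOperator\Br{Br}

\begin{document}

\title{Nonsolvable subfields of division algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

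\begin{abstract}
Neftin characterized the solvable Galois groups of tamely ramified maximal subfields of division algebras over a number field $K$, and asked whether solvability can be dropped. We show that his criterion holds for all finite groups over $\Q(\sqrt{-1})$ and over infinitely many other fields, and that it implies admissibility over every number field containing $\sqrt{-1}$.

We also prove that a finite group is admissible over every number field if and only if its Sylow subgroups are abelian of rank at most two, and we prove the $\Q$-admissibility conjecture for groups whose $2$-Sylow subgroups are abelian, or are dihedral or semidihedral of order at most $16$.
\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a number field. A finite extension $L/K$ is \emph{adequate} if $L$ is a maximal subfield of a division algebra with center $K$, and a finite group $G$ is \emph{$K$-admissible} if it is the Galois group of an adequate extension of $K$. Write $G(l)$ for an $l$-Sylow subgroup of $G$. By Schacher's criterion \cite[Proposition 2.6]{Sch}, a $G$-extension is adequate if and only if, for every $l$, there are two primes of $K$ whose decomposition groups contain an $l$-Sylow subgroup. Over $\Q$ this forces every $G(l)$ to be metacyclic, and the converse is expected.

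\begin{conj}\label{conj}
A finite group all of whose Sylow subgroups are metacyclic is $\Q$-admissible.
\end{conj}

Sonn \cite{Son} proved this for solvable groups. Over other fields the roots of unity matter. We say that $G$ satisfies \emph{Liedahl's condition} over $K$ (cf.\ \cite{Lid}) if every $G(l)$ has a presentation
\begin{equation}\label{pres}
\langle x,y\mid x^a=y^b,\ y^j=1,\ x^{-1}yx=y^t\rangle
\end{equation}
for which the automorphism $\zeta\mapsto\zeta^t$ of $\Q(\mu_j)$ fixes $K\cap\Q(\mu_j)$. Neftin \cite[Theorem 1.3]{Nef} showed that this condition is necessary for the existence of a tamely ramified adequate $G$-extension of $K$, for any $G$, and that it is sufficient when $G$ is solvable. He raised the following question \cite[Question 1.2]{Nef}.

\begin{ques}\label{ques}
Suppose that $G$ satisfies Liedahl's condition over $K$. Does $K$ have an adequate $G$-extension? Does it have a tamely ramified one?
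\end{ques}

Demeio \cite{Dem} has since solved the tame Grunwald problem for all solvable groups, but much less is known for nonsolvable ones. Several small groups have been treated individually. For example, $A_5$ and $\PSL_2(11)$ are admissible over every number field \cite{GS,FF,Fei}, and $M_{11}$ is $\Q$-admissible \cite{KN}. The closest earlier work is that of K\"onig, Legrand and Neftin \cite[Theorems 5.3 and 5.4]{KLN}. They proved that $\PSL_2(p)$ and $\PGL_2(p)$ are $K$-admissible if $p\equiv\pm3\pmod 8$ and $\sqrt{-1}\notin K$, and that $\PSL_2(p)$ is $\Q$-admissible for a set of primes of density $5/8$. To our knowledge, neither part of Question \ref{ques} had been settled for any number field.

\begin{thm}\label{main}
Let $K$ be a number field, and let $G$ be a finite group which satisfies Liedahl's condition over $K$ and has no quotient $M_{11}$. Assume one of the following:
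\begin{enumerate}
\item[(a)] the field $K_0:=K\cap\Q(\mu_{2^\infty})$ is not real;
\item[(b)] $G(2)$ is abelian, or is dihedral or semidihedral of order at most $16$.
\end{enumerate}
Then $G$ is $K$-admissible. Moreover, $K$ has a tamely ramified adequate $G$-extension provided that
\begin{equation}\label{star}
\sqrt{-1}\notin K,\quad\text{or every quadratic subfield of $K$ lies in $\Q(\mu_8)$.}
\end{equation}
\end{thm}

The assumption on $M_{11}$ follows from Liedahl's condition as soon as $K$ contains $\sqrt{-1}$ or $\sqrt2$. The groups it excludes are products of $M_{11}$ with a group of odd order, and we reduce Question \ref{ques} for them to $M_{11}$ itself, which is the subject of \cite{KN}.

In particular, Neftin's theorem holds over $\Q(\sqrt{-1})$ for all finite groups. Theorem \ref{main} also determines the groups that are admissible over every number field, and it raises the density $5/8$ above to $7/8$; see Section \ref{cons.sec}.

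We do not settle Question \ref{ques} in full. When $K_0$ is real, the theorem leaves out the nonsolvable groups with quaternion $2$-Sylow subgroups, or with dihedral or semidihedral ones of order greater than $16$. These include $\SL_2(p)$, which is known to be a Galois group over $\Q$ for only a few primes $p$ \cite{Kar}. Nor do we prove tameness when \eqref{star} fails.

Our reduction to groups without normal subgroups of odd order follows Chillag and Sonn \cite{CS}. As in \cite{Nef}, we apply Neukirch's embedding theorem over a subfield of $K$ with few roots of unity. As in \cite{KLN}, we obtain large decomposition groups by specializing covers near their branch loci. The main new ingredient is a supply of $\PGL_2(q)$-covers of rational surfaces, defined over small fields, whose inertia groups have large $2$-power order. They come from cyclic covers of elliptic curves branched at two points. The underlying complex local systems are those of elliptic hypergeometric integrals \cite{GP}, and related curves were used by Mestre \cite{Mes2} and Ellenberg \cite{Ell} to construct real multiplication. For $\PSL_2(p)$ with $p\equiv\pm3\pmod8$ we apply Shih's twisting construction \cite{Shih} to several Shimura curves.

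\section{Specializations and embedding problems}

\subsection{Specializations of covers}

Let $X$ be a geometrically integral variety over a number field $k$. An \emph{$H$-cover} of $X$ is a geometrically connected $H$-torsor over a smooth dense open subset, and points of $X$ are always taken in that subset. A point over a field $k'\supseteq k$ gives a homomorphism $G_{k'}\to H$, its \emph{specialization}. Over a local field the specialization is locally constant, so the open subset may be shrunk freely. A point lifts to the quotient of the torsor by a subgroup $H_1\le H$ if and only if the image of its specialization is conjugate into $H_1$.

An \emph{arc} over $k'$ is a point over the field of algebraic Laurent series in $k'((s))$. For example, a curve meeting a divisor transversally at a $k'$-point gives an arc. The specialization at an arc is a homomorphism $\hat\Z(1)\rtimes G_{k'}\to H$. We write $\langle g\rangle$ for the image of $\hat\Z(1)$, called the \emph{inertia} of the arc, and $\rho_0$ for the restriction to $G_{k'}$. If $\omega$ is the cyclotomic character, then
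\begin{equation}\label{bcl}
\rho_0(\sigma)\,g\,\rho_0(\sigma)^{-1}=g^{\omega(\sigma)}\qquad(\sigma\in G_{k'}).
\end{equation}
The next lemma is a simple variant of \cite[Theorem 1.1]{KLN}.

\begin{lem}\label{arc}
\begin{enumerate}
\item[(a)] Given an arc over a local field $k'$, some $k'$-point has specialization $\rho_0$.
\item[(b)] Given an arc over a number field $k'$, for almost all primes $\fp$ of $k'$ some $k'_\fp$-point has inertia group $\langle g\rangle$ and decomposition group $\langle g,\rho_0(\mathrm{Frob}_\fp)\rangle$.
\item[(c)] Suppose that near a point of a smooth model of $X_{\bar k}$ the branch locus consists of two smooth divisors crossing transversally. Let $D$ be the image of the local fundamental group. Then $D$ is the decomposition group of a $k_\fp$-point for almost all $\fp$ that split completely in a suitable number field.
\end{enumerate}
\end{lem}

\begin{proof}
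On a punctured \'etale neighborhood of $s=0$, the torsor agrees with the torsor on $\Gm$ given by the same homomorphism. By the inverse function theorem, this neighborhood has a local point above every small $s_0\neq0$. The specialization there is $\sigma\mapsto g^{\kappa(\sigma)}\rho_0(\sigma)$, where $\kappa$ is the Kummer cocycle of $s_0$. For (a), let $s_0$ be an $|H|$-th power. For (b), let its valuation be $1$ modulo $|H|$.

In (c), after a finite extension of constants containing $\mu_{|H|}$, Abhyankar's lemma shows that the torsor is \'etale locally induced from the cover given by $|H|$-th roots of local equations $s_1,s_2$ of the divisors. Choose small values of $s_1,s_2$ that generate $k_\fp^\times$ modulo $|H|$-th powers.
\end{proof}

\begin{defn}
Let $k\subseteq K$, and consider an $H$-cover of a $k$-rational variety. It is \emph{$K$-adequate} if for every $l$ with $H(l)$ noncyclic there are two primes $\fp$ of $K$, and for each a $K_\fp$-point whose decomposition group contains an $l$-Sylow subgroup. We require all these primes to be unramified of degree one over distinct rational primes not dividing $|H|$. The cover is \emph{tame} if it has a tamely ramified specialization over the completion of $k$ at each prime dividing $|H|$.
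\end{defn}

By Lemma \ref{arc}(b) and Chebotarev's theorem, the requirement at $l=2$ holds if there is an arc over a number field $k'$ such that
\begin{equation}\label{crit}
|\langle g\rangle|=|H(2)|/2\ge4\quad\text{and}\quad\sqrt{-1}\notin Kk'.
\end{equation}
Indeed, at a prime of norm $3$ modulo $4$, Frobenius acts on $\langle g\rangle$ by an automorphism of even order.

\begin{lem}\label{hit}
Given a $K$-adequate $H$-cover over $k$ and a finite extension $K'/K$, there is an $H$-extension $L/k$, linearly disjoint from $K'$, such that $LK/K$ is adequate. If the cover is tame, $L/k$ can be taken to be tamely ramified.
\end{lem}

\begin{proof}
On a rational variety, Hilbert's irreducibility theorem is compatible with weak approximation \cite[\S\S3.4--3.5]{Ser}. So we may approximate the given local points by a $k$-point whose specialization is surjective on $G_{K'}$. Schacher's criterion then holds for the noncyclic Sylow subgroups by construction, and for the cyclic ones by Chebotarev's theorem.
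\end{proof}

\subsection{Groups with metacyclic Sylow subgroups}

From now on $p$ is an odd prime and $q>3$ is $p$ or $p^2$. Let $n\ge4$ be the largest power of $2$ such that $q\equiv\pm1\pmod n$. Thus $n=4$ exactly when $q=p\equiv\pm3\pmod8$.

Let $G$ be a nonsolvable group with metacyclic Sylow subgroups, $N$ its largest normal subgroup of odd order, and $H=G/N$. By the theorems of Gorenstein--Walter, Brauer--Suzuki and Alperin--Brauer--Gorenstein, $H$ is one of the following groups (see \cite{CS}). The order of $H(2)$ is given in brackets.
\begin{equation}\label{list}
\begin{array}{l|l}
H(2)&H\\ \hline
\text{dihedral}&\PSL_2(q)\ [n],\quad \PGL_2(q)\ [2n],\quad A_7\ [8]\\
\text{quaternion}&\SL_2(q)\ [2n],\quad \Gamma^-(q)\ [4n],\quad 2.A_7\ [16]\\
\text{semidihedral}&M(q)\ [2n],\quad \Gamma^+(q)\ [4n],\quad M_{11}\ [16]
\end{array}
\end{equation}
Here $\Gamma^\pm(q)$ are the two double covers of $\PGL_2(q)$ that contain $\SL_2(q)$. The group $M(q)$ is defined for $q=p^2$. Among the three subgroups of index two in $\mathrm{P\Gamma L}_2(q)$, it is the one with no involution outside $\PSL_2(q)$.

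\begin{lem}\label{split}
We have $G=N\rtimes H$, and the product is direct if $H$ is simple. If $l$ divides both $|N|$ and $|H|$, then $G(l)\cong N(l)\times H(l)$ and both factors are cyclic.
\end{lem}

\begin{proof}
The commutator subgroup $H'$ is quasisimple, of index at most two, and its center has order at most two. Consider an extension of $H$ by an elementary abelian $l$-group $V$, with $l$ odd, which has metacyclic Sylow subgroups. Then $\dim V\le2$. If $l\nmid|H|$ the extension splits.

Suppose $l$ divides $|H|$. If $H'$ acts nontrivially on $V$, its image is a perfect subgroup of $\SL_2(l)$ of order divisible by $l$, hence all of $\SL_2(l)$. A central element then acts as $-1$, so the extension splits. It therefore contains a group of order $l^3$ and exponent $l$, which is not metacyclic. Thus $H'$ acts trivially. The Schur multiplier of $H'$ is a $2$-group unless $H'$ covers $A_6$ or $A_7$, and the triple covers of these groups have non-metacyclic $3$-Sylow subgroups. So the extension splits over $H'$, and hence over $H$. Induction on the order of the solvable group $N$ now gives $G=N\rtimes H$.

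A perfect group that acts trivially on the factors of a normal series acts trivially. As $\SL_2(l)$ has no nonabelian simple subgroup, a simple $H$ therefore centralizes $N$. Finally, $N$ has a Sylow tower \cite[IV.5.10]{Hup}, so $N(l)$ is a factor of a characteristic series of $N$. If $l$ divides $|H|$, then $H'$ acts trivially on this factor by the above, whence $G(l)\cong N(l)\times H(l)$. Since $G(l)$ has two generators, both factors are cyclic.
\end{proof}

\subsection{Embedding problems with kernel of odd order}

We use Neukirch's theorem \cite[(9.5.5)]{NSW} in the following form. A split embedding problem $G\to\Gal(L/k)$, whose kernel is solvable of order prime to the number of roots of unity in $L$, has a surjective solution inducing prescribed local solutions at any finite set of primes.

\begin{prop}\label{red}
Let $G=N\rtimes H$ be as above, and assume Liedahl's condition for $G$ over $K$. Let $L'/K$ be an adequate $H$-extension. Suppose that
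\begin{enumerate}
\item[(i)] $L'=LK$, where $k\subseteq K_0$ and $L/k$ is an $H$-extension linearly disjoint from $K(\mu_{|G|})$; or
\item[(ii)] $H$ is simple.
\end{enumerate}
Then $K$ has an adequate $G$-extension, which is tamely ramified if $L'/K$ is.
\end{prop}

\begin{proof}
In both cases $\Gal(L'(\mu_{|G|})/K)=H\times\Gal(K(\mu_{|G|})/K)$. For each $l$ dividing $|N|$ we choose two primes $\fp$ of $K$ of degree one, all lying over distinct large rational primes, as follows.

If $l\nmid|H|$, take their Frobenius to be $(1,\sigma)$, where $\sigma$ acts on $\mu_j$ by the exponent $t$ of \eqref{pres}. Then $G(l)$ is a quotient of the tame Galois group of $K_\fp$. If $l$ divides $|H|$, take their Frobenius to be $(h,1)$, where $h$ generates $H(l)$. Then $K_\fp$ has a totally ramified $N(l)$-extension, and Lemma \ref{split} applies. In either case the local embedding problem at $\fp$ has a solution with image $G(l)$.

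In case (i), $L$ contains no $\mu_l$ with $l$ dividing $|N|$. Apply Neukirch's theorem over $k$, prescribing the above solutions at the chosen primes, and the solutions given by the section $H\to G$ at the primes dividing $|G|$. Then restrict the solution to $G_K$. In case (ii) we have $G=N\times H$. Apply Neukirch's theorem to $N$ over $\Q$, prescribing the $N$-components of the same local solutions, and take the compositum with $L'$.

For every $l$, two decomposition groups of the resulting extension of $K$ contain an $l$-Sylow subgroup of $G$; for $l\nmid|N|$ this is inherited from $L'$. So the extension has group $G$ and is adequate. Its completions at the primes dividing $|G|$ are those of $L'$.
\end{proof}

\section{Galois groups of adequate extensions}

\subsection{Proof of Theorem \ref{main}}

The following theorem is proved in Section \ref{covers.sec}.

\begin{thm}\label{covers}
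Let $H\neq M_{11}$ be a group in \eqref{list} which satisfies Liedahl's condition over $K$, and assume (a) or (b) of Theorem \ref{main} for $H$. If \eqref{star} holds, there is a tame $K$-adequate $H$-cover over a subfield of $K_0$. If \eqref{star} fails, then $H$ is simple and $K$-admissible.
\end{thm}

\begin{proof}[Proof of Theorem \ref{main}]
For solvable $G$ this is \cite[Theorem 1.3]{Nef}. Otherwise write $G=N\rtimes H$. The group $H$ satisfies Liedahl's condition, since $H(2)\cong G(2)$ and its other Sylow subgroups are abelian. If \eqref{star} holds, combine Theorem \ref{covers}, Lemma \ref{hit} with $K'=K(\mu_{|G|})$, and Proposition \ref{red}(i). If it fails, combine Theorem \ref{covers} and Proposition \ref{red}(ii).
\end{proof}

\subsection{Consequences}\label{cons.sec}

Liedahl's condition for $M_{11}$ says that $K\cap\Q(\mu_8)\subseteq\Q(\sqrt{-2})$. Together with the necessity proved in \cite{Nef}, Theorem \ref{main} therefore gives the following.

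\begin{cor}
Let $K$ be $\Q(\mu_{2^s})$ with $s\ge2$, or any number field that contains $\zeta-\zeta^{-1}$ but not $\sqrt{-1}$, where $\zeta$ is a root of unity of order $2^s\geq 16$. A finite group is the Galois group of a tamely ramified adequate extension of $K$ if and only if it satisfies Liedahl's condition over $K$.

Over any number field containing $\sqrt{-1}$, every finite group satisfying Liedahl's condition is admissible.
\end{cor}

\begin{cor}
A finite group is admissible over every number field if and only if its Sylow subgroups are abelian of rank at most two.
\end{cor}

\begin{proof}
Sufficiency is a case of Theorem \ref{main}(b). Necessity is well known. If $l^a=|G(l)|$, then $\Q(\mu_{l^a})$ has only one prime above $l$. Admissibility over this field makes $G(l)$ the group of a tame extension of a local field containing $\mu_{l^a}$, and such a group is abelian of rank at most two.
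\end{proof}

\begin{cor}
Conjecture \ref{conj} holds for all groups whose $2$-Sylow subgroups are abelian, or are dihedral or semidihedral of order at most $16$. In particular, $\PSL_2(p)$ is $\Q$-admissible for $p\not\equiv\pm1\pmod{32}$, and $\PSL_2(p^2)$ is $\Q$-admissible for $p\not\equiv\pm1\pmod{16}$.
\end{cor}

\begin{proof}
Use Theorem \ref{main}(b) if $M_{11}$ is not a quotient, and \cite{KN} with Proposition \ref{red}(ii) if it is.
\end{proof}

Restricting the covers of Theorem \ref{covers} to a general line also realizes these groups $\PSL_2(q)$ regularly over $\Q(T)$. This includes primes such as $p=311$, for which $2,3,5,7$ are all squares, so that the classical realizations of Shih and Malle do not apply.

\section{Proof of Theorem \ref{covers}}\label{covers.sec}

We first list the cases. Suppose $H(2)$ is nonabelian, of order $2j$. In any presentation \eqref{pres} of it, $y$ has order $j$. Moreover $t\equiv-1\pmod j$ in the dihedral and quaternion cases, and $t\equiv j/2-1\pmod j$ in the semidihedral case. In particular $\sqrt{-1}\notin K$.

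If such a $K_0$ is not real, then $K_0=\Q(\zeta-\zeta^{-1})$ for a root of unity $\zeta$ of $2$-power order $\nu\ge8$, and the image of $G_{K_0}$ in $\Z_2^\times$ is topologically generated by $\nu/2-1$. Liedahl's condition becomes
\begin{equation}\label{nu}
j\le\nu/2\ \text{ (dihedral, quaternion)},\qquad j=\nu\ \text{ (semidihedral)}.
\end{equation}
Let $F_j$ be the maximal real subfield of $\Q(\mu_j)$, so that $F_{\nu/2}\subseteq K_0$. If instead $K_0$ is real, then hypothesis (b) holds. Comparing with \eqref{list}, we are left with:
\begin{itemize}
\item $\PSL_2(p)$ with $n=4$, for any $K$ (Section \ref{klein.sec});
\item $\PGL_2(q)$, $M(q)$, and $\PSL_2(q)$ with $n\ge8$, when $F_{n/2}\subseteq K$ (Section \ref{proj.sec});
\item $\PSL_2(q)$ with $n=16$, when $K_0$ is real (Section \ref{16.sec});
\item $\SL_2(q)$ and $\Gamma^\pm(q)$ when $K_0$ is not real, and $\Gamma^+(p)$ with $n=4$ (Section \ref{double.sec});
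\item $A_7$ and $2.A_7$ (Section \ref{a7.sec}).
\end{itemize}

Put $q^*=\pm q\equiv1\pmod4$. Given a $\PGL_2(q)$-cover of $X$, we write $X'\to X$ for the double cover corresponding to $\PSL_2(q)$. We call an arc a \emph{cusp} if its inertia has order $p$. The following three facts come from \eqref{bcl} and Lemma \ref{arc}(a).
\begin{enumerate}
\item[(A)] At a cusp, $\rho_0$ is triangular with eigenvalue ratio $\omega\bmod p$. Hence the pullback of $X'$ to the cusp is obtained by adjoining $\sqrt{q^*}$.
\item[(B)] A cusp over a $2$-adic field yields a point whose inertia group is a $p$-group. If $n\ge8$, then $q^*\equiv1\pmod8$ and this point lifts to $X'$.
\item[(C)] An arc over a $p$-adic field with inertia of even order yields a tamely ramified specialization, since the normalizer of its inertia has order $2(q\pm1)$.
\end{enumerate}

\subsection{The groups $\PSL_2(p)$ for $p\equiv\pm3\pmod 8$}\label{klein.sec}

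Here $2$ is a nonsquare modulo $p$, and $p^*\equiv5\pmod8$. Let $C$ be one of the modular curves $X_0(2)$, $X_0(6)$ or one of the Shimura curves $X^6$, $X^{10}$, $X^{22}$, with level or discriminant prime to $p$. All five have genus zero. Let $W$ be the Atkin--Lehner group of $C$. We use the standard facts on canonical models, CM points and real points in \cite{Shi,Ogg}.

Full level $p$ structure for the adjoint group gives a $\PGL_2(p)$-cover of $X=C/W$ over $\Q$. Its geometric monodromy is reduction modulo $p$. This is onto by strong approximation and because $w_2$ is represented by an element of norm $2$. As in \cite{Shih}, the reciprocity law for connected components shows that $X'$ is the twist by $\Q(\sqrt{p^*})$ of the double cover $C/W^+\to X$, where $W^+=\{w_d:(\frac dp)=1\}$.

The curve $X_0(2)$ is needed only later, so let $C$ be one of the other four. Then $|W|=4$. Each $w_d\ne1$ has two fixed points, which form the fiber above a point $x_d\in X(\Q)$. The cover $X'\to X$ is branched at two of the three points $x_d$, so $X'\cong\PP^1_\Q$. The fixed points of $w_d$ have complex multiplication by a field $E_d$. For $d>2$ we have $E_d=\Q(\sqrt{-d})$, and the fixed points generate the field $\Q(\sqrt c)$ given by
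\[
\begin{array}{c|cc|cc|cc|cc}
C&\multicolumn{2}{c|}{X^6}&\multicolumn{2}{c|}{X_0(6)}&\multicolumn{2}{c|}{X^{10}}&\multicolumn{2}{c}{X^{22}}\\ \hline
d&3&6&3&6&5&10&11&22\\
c&-3&-3&1&2&-1&-2&-11&-11
\end{array}
\]
Indeed, in each case $E_d(\sqrt c)$ is the Hilbert class field of $E_d$. We have $c>0$ for $X_0(6)$, and $c<0$ for the Shimura curves, which have no real points. On $X^6$ we also have $E_2=\Q(\sqrt{-1})$, with inertia of order $4$ at $x_2$.

The inertia at $x_d$ has even order and lies in the torus $T_d\subset\PGL_2(p)$ defined by $E_d$. So for an arc through $x_d$, the map $\rho_0$ takes values in the dihedral normalizer of $T_d$. By Shimura reciprocity it maps $G_{E_d}$ into $T_d$. Complex conjugation acts through an element that conjugates $E_d$, so it maps outside $T_d$. By Lemma \ref{arc}(b), the $\PSL_2(p)$-cover of $X'$ is therefore $K$-adequate if a point of $X'$ above $x_d$ has even inertia and has a residue field $k'$ with $E_d\not\subseteq Kk'$.

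On $X^6$, the point $x_2$ has this property whenever $\sqrt{-1}\notin K$. For $1\ne w_d\in W^+$ we have $k'=\Q(\sqrt{cp^*})$, and the property holds if
\begin{equation}\label{squares}
\text{neither $-d$ nor $-cdp^*$ is a square in $K$.}
\end{equation}
Consequently the cover obtained from $X^6$ is $K$-adequate whenever \eqref{star} holds.

\begin{lem}\label{six}
The $\PSL_2(p)$-cover obtained from $X^6$ is tame. Over every $2$-adic field it also has a specialization with image $(\Z/2)^2$.
\end{lem}

\begin{proof}
Let $d\in\{3,6\}$ be the nonsquare modulo $p$. The points of $X'$ above $x_2$ and $x_d$ are rational. One of the tori $T_2,T_d$ has order $p-1$ and the other has order $p+1$. So every odd prime is prime to the order of one of their normalizers, and Lemma \ref{arc}(a) gives a tame specialization at that prime.

Let $\Lambda$ be the group of units of $\Z[\frac16]\langle I,J\rangle$ modulo its center, where $I^2=-1$, $J^2=-3$ and $IJ=-JI$. Let $\Lambda(p)$ be the kernel of the reduction $\Lambda\to\PGL_2(p)$. The group $\Lambda$ embeds in $\PGL_2(\Q_2)$ and acts on $\Omega=\PP^1\setminus\PP^1(\Q_2)$. By \v Cerednik's theorem \cite{Cer} (see also \cite[III.5]{BC}), our cover of $X$ is isomorphic over $\Q_2$ to $\Lambda(p)\backslash\Omega\to\Lambda\backslash\Omega$. There is no unramified twist, because we have divided by $w_2$.

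Let $k'$ be a $2$-adic field and let $\varphi:G_{k'}\to\Lambda$ have nontrivial finite image. Suppose the twist of $\PP^1$ by $\varphi$ has a $k'$-point. Then there are uncountably many $z$ on which $G_{k'}$ acts through $\varphi$. One of them has trivial stabilizer in $\Lambda$. It lies in $\Omega$ and gives a $k'$-point of $X$ with specialization $\varphi\bmod p$.

Take first an unramified $\varphi$ onto the group $\langle1+J\rangle$ of order $3$. The twisted conic has a point of odd degree, hence a rational point. This gives an unramified point of $X'$ over $\Q_2$, so the cover is tame.

Next let $J'$ be whichever of $J$ and $(1+I)J$ has norm $d'\in\{3,6\}$ a square modulo $p$. The group $\langle I,J'\rangle\cong(\Z/2)^2$ embeds in $\PSL_2(p)$. Twisting by $k'(\sqrt a,\sqrt b)$ gives the conic of the quaternion algebra $(-a,-d'b)$. Fix a nonsquare $a$. Since $k'$ has at least eight square classes, this algebra splits for at least four classes $b$, and we choose one different from $1$ and $a$.
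\end{proof}

This proves Theorem \ref{covers} for $\PSL_2(p)$ under \eqref{star}. It remains to prove that $\PSL_2(p)$ is $K$-admissible when $\sqrt{-1}\in K$. For $p=5,11$ this is known \cite{GS,FF,Fei}, so we exclude these primes. If $K$ has two primes above $2$, approximate the points of Lemma \ref{six} at both of them and use Hilbert's theorem over $K$.

Otherwise, let $\Delta$ be the group of rational square classes that become squares in $K$. It contains $-1$, and it injects into $\Q_2^\times/\Q_2^{\times2}$, which has order $8$. The class $-cdp^*$ is $-3p^*$ for $X_0(6)$ and $5p^*$ for $X^{10}$. Both classes are nontrivial and are $2$-adic squares, so neither lies in $\Delta$. If \eqref{squares} fails for both curves, then $\Delta$ is generated by $-1$, one of $3,6$, and one of $5,10$. But then \eqref{squares} holds for $X^{22}$. So one of the three covers is $K$-adequate, and Lemma \ref{hit} applies.

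\subsection{A family of $\PGL_2(q)$-covers}\label{family.sec}

Let $n\ge8$, and write $n=me$, where $m\in\{2,4\}$ and $4\mid e$. Let $\cH$ be the moduli stack over $\Q$ of triples $(E,R,S)$, where $E$ is an elliptic curve, $R$ is a point of order $m$, and $S$ is a point such that $P:=eS+R\ne O$. It is a geometrically irreducible surface, and is generically a scheme. Since $nS=mP$, there is a function $f$ on $E$ with divisor
\[
m\bigl((P)-(O)\bigr)-n\bigl((S)-(O)\bigr).
\]
An $n$-th root of $f$ defines a $\mu_n$-torsor on $E^\circ=E\setminus\{O,P\}$. After fixing an embedding $\mu_n\to\bar\F_p^\times$, we obtain a character $\chi$ of the geometric fundamental group of $E^\circ$.

The local monodromies of $\chi$ have order $e$, and $\chi^e$ is the unramified character attached to $P-eS=R$. Thus $\chi$ has order $n$. Conversely, every character of order $n$ with these local monodromies comes from a unique pair $(R,S)$. So $\pi_1(\cH_\C)$ is the stabilizer of $\chi$ in the pure mapping class group of $E^\circ$.

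For odd $a$ the space $H^1(E^\circ,\chi^a)$ has dimension two. Rescaling $f$ only twists it by a character of the base, so we get projective representations
\[
\rho_a:\pi_1(\cH_{\Q(\mu_n)})\to\PGL_2(\bar\F_p).
\]
Poincar\'e duality gives $\rho_{-a}\cong\rho_a$. The automorphism
\[
\theta(E,R,S)=(E,R,S-R)
\]
fixes $P$. A comparison of divisors shows that it replaces $f$ by $f^{1+e}$ up to constants and $n$-th powers. Hence $\theta^*\rho_a\cong\rho_{(1+e)a}$. Put $\rho=\rho_1$.

\begin{lem}\label{mono}
The geometric image of $\rho$ is conjugate to $\PGL_2(q)$. For an arc over $\C$ along which $E$ has reduction of type $I_j$, the following hold.
\begin{enumerate}
\item[(a)] If $j=0$, the inertia is unipotent. If $j=1$ and $P$ does not reduce to $O$, the arc is a cusp.
\item[(b)] Suppose that in the component group $\Z/j$ the point $R$ has order $r>1$ and $P$ has class $i\neq0$. Then the inertia has order $er/\gcd(i,er)$.
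\end{enumerate}
Moreover, there is a crossing as in Lemma \ref{arc}(c) for which $D$ is a $p$-Sylow subgroup.
\end{lem}

\begin{proof}
The group $\pi_1(E^\circ)$ is free on standard generators $\alpha,\beta$ of the handle and a loop $\gamma$ around one puncture. A loop around the other puncture is $\alpha\beta\alpha^{-1}(\gamma\beta)^{-1}$. Put $y=\chi(\gamma)\ne1$ and $z=\chi(\beta)$. Each cohomology class contains a unique cocycle $\xi$ with $\xi(\gamma)=0$, and we use the coordinates $A=\xi(\alpha)$, $B=\xi(\beta)$.

A product of powers of the Dehn twists about $\beta$ and $\gamma\beta$ has the form
\[
\tau:\ \alpha\mapsto(\gamma\beta)^{i'}\alpha\beta^i,\qquad\beta\mapsto\beta,\qquad\gamma\mapsto\gamma.
\]
It fixes $\chi$ when $(yz)^{i'}z^i=1$, and it then acts by $(A,B)\mapsto(z^{-i}A+\lambda B,B)$ for some $\lambda$. In (b) the monodromy is $\tau$ with $i'=j-i$, where $\beta$ and $\gamma\beta$ are the vanishing cycles. The value $z^e$ is the Weil pairing of $R$ with the vanishing cycle, so it has order $r$. Thus $z$ has order $er$, which proves (b).

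Now choose $\alpha,\beta$ with $\chi(\alpha)=1$, as we may since $\chi$ has cyclic image. Then $z$ and $yz$ have order $n$. The twist about $\alpha$ is $\beta\mapsto\beta\alpha$. The twist about the curve $[\alpha,\beta]$, which surrounds both punctures, conjugates $\alpha$ and $\beta$ by $[\alpha,\beta]$. These two twists fix $A$, and act respectively by
\begin{equation}\label{transv}
B\mapsto B+zA,\qquad B\mapsto B+(1-z)^2A.
\end{equation}
If $j=0$, the monodromy is a power of the second twist. If $j=1$, the divisor of $f$ avoids the node, so $\chi$ is trivial on the vanishing cycle and the monodromy is the first twist. This proves (a).

Consider the Tate curve $\Gm/s^\Z$ with $R\in\mu_m$, and take $(s,S)$ as coordinates. The divisors $s=0$ and $S^eR=1$ cross transversally, and the monodromies around them are the two maps \eqref{transv}. The ratio $(1-z)^2/z=z+z^{-1}-2$ generates the field $\F_q$, because $q$ is the least power of $p$ that is $\pm1$ modulo $n$. So these maps generate a group $D$ of order $q$.

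Taking $i=1$ and a suitable $i'$ gives an element $\tau$ that acts with order $n$. A direct computation gives
\[
\lambda=\frac{(z^{-1}-1)(1-y)}{(yz-1)(z-1)}\ne0,
\]
so $\tau$ does not normalize $D$. Applying $x\mapsto x^q$ to the coefficients turns $\rho$ into $\rho_q\cong\rho$. By Lang's theorem the image is therefore conjugate into $\PGL_2(q)$. It contains two distinct $p$-Sylow subgroups, hence $\PSL_2(q)$. As it has an element of order $n$, it is all of $\PGL_2(q)$.
\end{proof}

The group $\Gal(F_n/F_e)$ is cyclic of order $m$, generated by the class of $1+e$. It permutes the geometric representations $\rho_a$ by multiplying the index, as $\theta$ does. Hence, for a suitable isomorphism $\Gal(F_n/F_e)\cong\langle\theta\rangle$, the class of $\rho$ is Galois invariant on the corresponding twist $X$ of $\cH$ over $F_e$. In $\PGL_2(\bar\F_p)$ the group $\PGL_2(q)$ is self-normalizing and has trivial centralizer. So $\rho$ extends uniquely to a $\PGL_2(q)$-cover of $X$ over $F_e$. By uniqueness, this cover agrees with $\rho$ over $\Q(\mu_n)$.

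\begin{lem}\label{odd}
At a prime not dividing $2p$, all specializations of this cover are tamely ramified. The same holds for the cover of $X_0(2)/w_2$ in Section \ref{klein.sec}.
\end{lem}

\begin{proof}
After adjoining $\mu_n$, a specialization is the projectivization of a summand of $H^1(Z,\bar\F_p)$, where $Z\to E$ is the complete curve given by $\sqrt[n]f$. The direct image of $\F_2$ on $E^\circ$ is an iterated extension of constant sheaves. Since $E$ has a rational point of order two, Galois acts on $H^1(E^\circ,\F_2)$, and hence on $H^1(Z,\F_2)$, through a $2$-group. So the $4$-torsion of the Jacobian of $Z$ is rational over a Galois extension of $2$-power degree. By Raynaud's criterion \cite[IX, 4.7]{SGA} the Jacobian is semistable there, and inertia acts unipotently on its $p$-torsion. Thus the inertia group of the specialization is a $\{2,p\}$-group.

A point of $X_0(2)/w_2$ gives, over a quadratic extension, an elliptic curve with a point of order two, and the same argument applies.
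\end{proof}

We shall also use that, for $n\ge8$,
\begin{equation}\label{norm}
q^*\text{ is a norm from $F_n$ to $F_{n/2}$.}
\end{equation}
This is clear if $q=p^2$. If $q=p$, then $p$ splits completely in the totally real field $F_n$, which is unramified outside $2$. So $q^*$ is a local norm everywhere except possibly at the unique prime above $2$. The product formula and Hasse's norm theorem give \eqref{norm}.

\subsection{The groups $\PGL_2(q)$, $\PSL_2(q)$ and $M(q)$}\label{proj.sec}

\begin{prop}\label{affine}
Let $n\ge4$ and $k=F_{n/2}$. There are an affine space $X$ over $k$, a polynomial $b$ on $X$, and a $\PGL_2(q)$-cover of $X$ with the following properties.
\begin{enumerate}
\item The polynomial $b$ is a product of linear forms over $F_n$. The inertia along $b=0$ has order $n$, and along every other divisor of $X$ it is a $p$-group.
\item There is a cusp over $k$.
\item $X'$ is $k$-rational and has an arc over $k$ with inertia of order $n/2$.
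\end{enumerate}
\end{prop}

\begin{proof}
For $n=4$, the cover of $X_0(2)/w_2$ has three branch points, with inertia of orders $4,p,2$. Let $b$ be the coordinate taking the values $0,1,\infty$ at these points, and let $X$ be the affine $b$-line. Then $X'$ is $w^2=p^*b$, and the assertions follow.

For $n\ge8$, use Section \ref{family.sec} with $m=2$. A general triple can be written uniquely as
\[
E:\ y^2=x(x-u)(x-v)+x^2,\qquad R=(0,0),\qquad S=(u,u),
\]
by scaling the line through $R$ and $S$ to have slope one. The third point of $E$ on that line is $(v,v)$, so $\theta$ interchanges $u$ and $v$. The twist $X$ is therefore the Weil restriction of $\A^1$ from $F_n$ to $k$. Let $b=uv$ be its norm form.

The discriminant of $E$ is $16b^2\delta$, where $\delta=(1-u-v)^2-4uv$. Along $u=0$ and $v=0$ the reduction is $I_2$, with $R$ and $P$ on the nonidentity component. Along the parabola $\delta=0$, which is $k$-rational, it is $I_1$. Lemma \ref{mono} gives (1) and (2).

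By (1), $X'\to X$ is branched exactly along $b=0$, so $X'$ is $w^2=cb$ for some $c\in k^\times$. Since $b$ is a square on the parabola, (A) shows that we may take $c=q^*$. By \eqref{norm}, $X'$ is the cone over a conic with a $k$-point, so it is rational. Finally, on any line through the origin other than the two axes, the reduction at the origin is $I_4$ and $R$ has class $2$. As $4\mid e$, so does $P$, and the inertia has order $n/2$. A $k$-rational line on the cone therefore gives the arc in (3).
\end{proof}

Assume $k=F_{n/2}\subseteq K$. Let $H=\PGL_2(q)$ with its cover of $X$, or let $n\ge8$ and $H=\PSL_2(q)$ with its cover of $X'$. The cover is tame by (B), (C) and Lemma \ref{odd}. The only Sylow subgroup of odd order that can be noncyclic is $H(p)$, for $q=p^2$, and it is a decomposition group by Lemmas \ref{mono} and \ref{arc}(c). For $\PSL_2(q)$, the arc in (3) satisfies \eqref{crit}. For $\PGL_2(q)$, Liedahl's condition gives $\sqrt{-1}\notin KF_n$, so an arc over $F_n$ transversal to $b=0$ satisfies \eqref{crit}. Hence the cover is $K$-adequate.

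Now let $q=p^2$ and $H=M(q)$. Then $p\equiv\pm(1+n/2)\pmod n$, so $\theta^*\rho$ is the conjugate of $\rho$ by the field automorphism. It follows that the composite of our cover with $X\to X/\theta$ is Galois with group $\mathrm{P\Gamma L}_2(q)$. Put $a=u+v$ and $\pi=(\zeta_n+\zeta_n^{-1})^2$. The three quadratic subextensions of $k(X/\theta)=k(a,b)$ are given by the square roots of
\[
\pi(a^2-4b),\qquad b,\qquad\pi b(a^2-4b).
\]
The first corresponds to $\PGL_2(q)$. On the diagonal $u=v$ we have $2S=R$, so $P=R$ and $\rho$ is unramified there. The inertia along $a^2=4b$ is thus generated by an involution outside $\PGL_2(q)$ that fixes $\sqrt b$. So $M(q)$ corresponds to the third extension, and we get an $M(q)$-cover of the surface
\[
w^2=\pi b(a^2-4b).
\]
This surface is $k$-rational, as one sees by putting $w=bw'$ and solving for $b$.

It is covered by $X'$, which supplies the tame points and the points needed for $H(p)$. The line $a=0$ lifts to the surface over $k'=k(\sqrt{-\pi})=\Q(\zeta_n-\zeta_n^{-1})$. The square of its inertia generator at $b=0$ generates the inertia of the line $u=-v$, of order $n/2$. So the inertia has order $n$. Liedahl's condition gives $\sqrt{-1}\notin Kk'$, and \eqref{crit} holds.

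\subsection{The groups $\PSL_2(q)$ with $n=16$}\label{16.sec}

We use Section \ref{family.sec} with $m=e=4$, so that the base field is $\Q$. Consider the pencil of genus one curves
\[
E_t:\ x+x^{-1}+y+y^{-1}=t
\]
in $\PP^1\times\PP^1$, with origin $(0,0)$. The map $(x,y)\mapsto(y,x^{-1})$ has order four and no fixed point on a general $E_t$. So it is the translation by a point $-R$ of order four. The map $(x,y)\mapsto(-x,-y)$ identifies $(E_t,R)$ with $(E_{-t},R)$.

The singular fibers are $I_8$ at $t=\infty$, $I_2$ at $t=0$, and $I_1$ at $t=\pm4$. The $j$-invariant thus has degree six in $t^2$, so $t^2$ is a coordinate on $X_1(4)$. Taking $S=(x,y)$, we see that $\cH$ is birational to $\Gm^2/\{\pm1\}$, with $\theta(x,y)=(y,x^{-1})$. Hence $X=T/\{\pm1\}$, where $T$ is the $\Q$-torus of elements $x\in F_{16}$ of norm one to $F_8$, and $t$ is the trace of $x$ to $\Q$.

We compute the inertia on $\PP^1\times\PP^1$ by Lemma \ref{mono}. At $t=\infty$, $\theta$ permutes the four boundary lines cyclically, so $r=4$ and $i\equiv2\pmod4$. At $t=0$, it interchanges the components $x+y=0$ and $xy=-1$, so $r=2$ and $i=1$. In both cases the inertia has order $8$, and so lies in $\PSL_2(q)$. All other inertia is unipotent. Since $\PP^1\times\PP^1$ is simply connected, $X'$ is a constant quadratic twist of $T\to X$.

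The curve $t=4$ in $T$ has genus zero and contains the smooth rational point
\[
x=\frac{1+\eta}{1-\eta},\qquad\eta=\sqrt{2+\sqrt2},
\]
for which $x+x^{-1}=2-4\sqrt2$. So $T$ has a cusp over $\Q$, and by (A) the twist is by $q^*$. In other words, $X'$ is the variety of elements of $F_{16}$ of norm $q^*$ to $F_8$. By \eqref{norm} it is isomorphic to $T$. It is therefore the Weil restriction of a conic with a point, and is $\Q$-rational.

If $K_0$ is real, an arc over $F_{16}$ transversal to a boundary line satisfies \eqref{crit}. The $p$-Sylow subgroup is treated as in Section \ref{proj.sec}, so the cover of $X'$ is $K$-adequate. Tame points away from $p$ are given by (B) and Lemma \ref{odd}. At $p$ we use (C). If $q=p$, then $F_{16}\subset\Q_p$, so the boundary lines are defined over $\Q_p$. If $q=p^2$, then $X'=T$, and Frobenius at $p$ acts as $\theta^2$. The curve $x+y=0$ is then a one-dimensional torus over $\Q_p$, so it has $\Q_p$-points. In either case there is an arc of $X'$ over $\Q_p$ with inertia of order $8$.

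\subsection{The double covers}\label{double.sec}

Assume first that $k=K_0$ is not real. Let $\Gamma=H$ if $H=\Gamma^\pm(q)$. If $H=\SL_2(q)$, let $\Gamma=\Gamma^+(q)$ when $2n=\nu$, and $\Gamma=\Gamma^-(q)$ when $2n<\nu$. Put $t=-1$ for $\Gamma^-(q)$ and $t=n-1$ for $\Gamma^+(q)$. By \eqref{nu} we have $F_n\subseteq k$, and $\omega(G_k)=\{1,t\}$ modulo $2n$.

Take the cover of Proposition \ref{affine} over $k$, and let $\ob\in\Br(k(X))[2]$ be the obstruction to lifting it to $\Gamma$. We study $\ob$ by the method of residues, as in \cite[Chapter 9]{Ser}.

\begin{lem}\label{obs}
The class $\ob$ is zero.
\end{lem}

\begin{proof}
The class is unramified along a divisor if the map from the inertia group has a lift to $\Gamma$ which is equivariant for the decomposition group, for then the central extension is inflated from the residue field. Such a lift exists when the inertia has odd order. Along $b=0$, the inertia generator $g$ lifts to an element $\tilde g$ of order $2n$. The normalizer of $\langle g\rangle$ acts on $\tilde g$ through the exponents $1$ and $t$, which are distinct modulo $n$. So \eqref{bcl} for $g$ implies \eqref{bcl} for $\tilde g$. Hence $\ob$ is unramified on the affine space $X$, and it is constant.

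Evaluate $\ob$ at a cusp. By (A), it is the obstruction to lifting $\omega\bmod p$, viewed as a map into the split torus of $\PGL_2(q)$. This comes from a class in $\Br(\Q)[2]$ that is trivial outside $p$ and $\infty$. As $k$ is totally imaginary and Galois of $2$-power degree, $\ob=0$ unless $p$ splits completely in $k$.

In that case $p\equiv1$ or $t\pmod{2n}$. Since $q\not\equiv\pm1\pmod{2n}$, we must have $\Gamma=\Gamma^+(q)$ and $q=p\equiv3\pmod4$. The $2$-part of the split torus is then generated by an involution outside $\PSL_2(q)$. This lifts to an involution of $\Gamma^+(q)$, so again $\ob=0$.
\end{proof}

Choose a lift. It is geometrically surjective because the central extension does not split. Multiply it by the quadratic character given by the square root of a new variable. We obtain a $\Gamma$-cover of $X\times\A^1$ and an $\SL_2(q)$-cover of $X'\times\A^1$, and every lift of a specialization of the original cover is a specialization of these.

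The arcs of Proposition \ref{affine} now have inertia of orders $2n$ and $n$, so \eqref{crit} holds. The $p$-Sylow subgroup and tameness at odd primes are unaffected by a kernel of order two. At the prime above $2$, a local homomorphism with inertia of odd order has a lift with inertia of odd order, since $\hat\Z$ is projective. So (B) proves tameness, except for $\SL_2(p)$ with $n=4$.

In this case $X'$ is the twist of $X_0(2)$ by $p^*$. The $2$-adic completion $k_\fp$ is totally ramified of even degree over $\Q_2$. So $k_\fp(\sqrt{p^*})$ is its unramified quadratic extension, and it contains infinitely many elements $z$ of norm $-2$. The curve
\[
E_z:\ y^2+(z^2-2/z)xy+y=x^3
\]
has unit discriminant $(z^2-2/z)^3-27$. It has a point of order two with $x=-z^{-2}$, and $w_2$ takes this point of $X_0(2)$ to the point given by $E_{-2/z}$, which is its conjugate. We thus obtain a $k_\fp$-point of $X'$ with unramified specialization, as required.

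It remains to treat $H=\Gamma^+(p)$ with $n=4$, this time over $k=\Q$. The obstruction $\ob\in\Br(\Q(b))$ is unramified on $\Gm$, and by Lemma \ref{obs} it is split by $\Q(\sqrt{-2})$. It is not constant. Otherwise the specializations of Lemma \ref{arc}(b) at $b=0$ would lift at almost all primes congruent to $5$ modulo $8$, whereas $\tilde g$ is not conjugate to $\tilde g^5$. So its residue at $b=0$ is $-2$, and $\ob=(-2,cb)$ for some $c\in\Q^\times$.

Pull the cover back to the plane by $cb=x^2+2y^2$. It stays geometrically connected, and $\ob$ becomes zero. Lift it and add a variable as before. An arc transversal to $x=\sqrt{-2}\,y$ has inertia of order $8$, and Liedahl's condition gives $\sqrt{-1}\notin K(\sqrt{-2})$. So \eqref{crit} holds. The $2$-adic point given by (B) has trivial obstruction, so it comes from the plane. At $p$ we apply (C) to the line $y=0$, and elsewhere we apply Lemma \ref{odd}. Hence the cover is tame.

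\subsection{The groups $A_7$ and $2.A_7$}\label{a7.sec}

The stabilizer $B\le H$ of a three-element subset is solvable, and it contains a $2$-Sylow and a $3$-Sylow subgroup of $H$. The other Sylow subgroups of $H$ are cyclic. By \cite[Theorem 3.3 and the proof of Theorem 1.3]{Nef}, there is an epimorphism $\varphi:G_\Q\to B$ with two properties. It is trivial at $2,3,5,7$. For $l=2,3$, its decomposition groups contain an $l$-Sylow subgroup at two rational primes lying below unramified degree one primes of $K$, the four primes being distinct.

By Mestre's theorem \cite{Mes1} (see also \cite[\S9.3]{Ser}), every homomorphism $G_\Q\to A_7$ is the specialization at $0$ of an $A_7$-cover of $\PP^1_\Q$ whose inertia groups are generated by $3$-cycles. Apply this to the image of $\varphi$ in $A_7$. If $H=2.A_7$, the obstruction to lifting the cover is unramified, hence constant, and it vanishes at $0$. So the cover lifts, and after a constant quadratic twist its specialization at $0$ is $\varphi$. In both cases the point $0$ shows that the cover is tame and $K$-adequate. This completes the proof of Theorem \ref{covers}. \qed

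\begin{thebibliography}{99}

\bibitem{BC} J.-F. Boutot and H. Carayol, \emph{Uniformisation $p$-adique des courbes de Shimura: les th\'eor\`emes de \v Cerednik et de Drinfeld}, Ast\'erisque 196--197 (1991).

\bibitem{Cer} I. V. \v Cerednik, \emph{Uniformization of algebraic curves by discrete arithmetic subgroups of $\PGL_2(k_w)$ with compact quotients}, Mat. Sb. 100 (1976).

\bibitem{CS} D. Chillag and J. Sonn, \emph{Sylow-metacyclic groups and $\Q$-admissibility}, Israel J. Math. 40 (1981), 307--323.

\bibitem{Dem} J. L. Demeio, \emph{Solvable descent and the Grunwald problem for solvable groups}, arXiv:2604.18099.

\bibitem{Ell} J. S. Ellenberg, \emph{Endomorphism algebras of Jacobians}, Adv. Math. 162 (2001).

\bibitem{FF} P. Feit and W. Feit, \emph{The $K$-admissibility of $\SL(2,5)$}, Geom. Dedicata 36 (1990).

\bibitem{Fei} W. Feit, \emph{$\PSL_2(11)$ is admissible for all number fields}, in: Algebra, arithmetic and geometry with applications, Springer, 2004.

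\bibitem{GP} S. Ghazouani and L. Pirio, \emph{Moduli spaces of flat tori and elliptic hypergeometric functions}, M\'em. Soc. Math. Fr. 164 (2020).

\bibitem{GS} B. Gordon and M. Schacher, \emph{The admissibility of $A_5$}, J. Number Theory 11 (1979).

\bibitem{SGA} A. Grothendieck, \emph{Groupes de monodromie en g\'eom\'etrie alg\'ebrique I} (SGA 7), Lecture Notes in Math. 288, Springer, 1972.

\bibitem{Hup} B. Huppert, \emph{Endliche Gruppen I}, Springer, 1967.

\bibitem{Kar} E. E. Karabiyik, \emph{The groups $\SL_2(\F_{13})$ and $\SL_2(\F_{19})$ are Galois over $\Q$}, arXiv:2609.03946.

\bibitem{KLN} J. K\"onig, F. Legrand and D. Neftin, \emph{On the local behaviour of specializations of function field extensions}, arXiv:1709.03094.

\bibitem{KN} J. K\"onig and D. Neftin, \emph{The admissibility of $M_{11}$ over number fields}, J. Pure Appl. Algebra 222 (2018).

\bibitem{Lid} S. Liedahl, \emph{Presentations of metacyclic $p$-groups with applications to $K$-admissibility questions}, J. Algebra 169 (1994).

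\bibitem{Mes1} J.-F. Mestre, \emph{Extensions r\'eguli\`eres de $\Q(T)$ de groupe de Galois $\tilde A_n$}, J. Algebra 131 (1990).

\bibitem{Mes2} J.-F. Mestre, \emph{Familles de courbes hyperelliptiques \`a multiplications r\'eelles}, in: Arithmetic algebraic geometry, Progr. Math. 89, Birkh\"auser, 1991.

\bibitem{Nef} D. Neftin, \emph{Tamely ramified subfields of division algebras}, J. Algebra 378 (2013).

\bibitem{NSW} J. Neukirch, A. Schmidt and K. Wingberg, \emph{Cohomology of number fields}, 2nd ed., Springer, 2008.

\bibitem{Ogg} A. P. Ogg, \emph{Real points on Shimura curves}, in: Arithmetic and geometry I, Progr. Math. 35, Birkh\"auser, 1983.

\bibitem{Sch} M. Schacher, \emph{Subfields of division rings I}, J. Algebra 9 (1968).

\bibitem{Ser} J.-P. Serre, \emph{Topics in Galois theory}, Jones and Bartlett, 1992.

\bibitem{Shih} K.-Y. Shih, \emph{On the construction of Galois extensions of function fields and number fields}, Math. Ann. 207 (1974).

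\bibitem{Shi} G. Shimura, \emph{Construction of class fields and zeta functions of algebraic curves}, Ann. of Math. 85 (1967).

\bibitem{Son} J. Sonn, \emph{$\Q$-admissibility of solvable groups}, J. Algebra 84 (1983).

\end{thebibliography}

\end{document}
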